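\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problemB}{Problem B}
\numberwithin{equation}{section}

\newcommand{\Hs}{\mathcal H}
\newcommand{\Ls}{\mathcal L}
\newcommand{\Ms}{\mathcal M}
\newcommand{\BH}{\mathcal B(\mathcal H)}
\newcommand{\KH}{\mathcal K(\mathcal H)}
\newcommand{\Cs}{\mathcal C}
\newcommand{\Is}{\mathcal I}
\newcommand{\Js}{\mathcal J}
\newcommand{\Gs}{\mathcal G}
\newcommand{\Os}{\mathcal O}
\newcommand{\Us}{\mathcal U}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Fs}{\mathcal F}
\newcommand{\cf}{\mathfrak c}

\begin{document}

\title{Density of reducible operators and the Macaev ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
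Voiculescu answered Halmos' eighth problem by showing that every operator on a separable infinite-dimensional Hilbert space becomes reducible after a small compact perturbation. We prove that the perturbation can always be taken from a given ideal if and only if that ideal is not contained in the Macaev ideal.

At the threshold, the failure is generic. For $T$ in a norm-dense $G_\delta$ set, every small Macaev perturbation of $T$ is irreducible, and so is every small trace-class or Schatten-class perturbation. Two operators approximately equivalent to such a $T$ are unitarily equivalent modulo the Macaev ideal only if they are unitarily equivalent.

The same threshold governs the quotients of $\BH$. Every $*$-automorphism of $\BH/\Cs_p$, $1\leqslant p<\infty$, is inner, with no additional set-theoretic axiom. For normed ideals not contained in the Macaev ideal, the continuum hypothesis yields outer automorphisms.
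\end{abstract}

\maketitle

\section{Introduction}

We work on a complex Hilbert space $\Hs$ of countably infinite dimension, and write $\BH$, $\KH$ and $\Cs_p$ for the bounded operators, the compact operators and the Schatten $p$-class. An operator is \emph{reducible} if it commutes with an orthogonal projection other than $0$ and $I$, and \emph{irreducible} otherwise. An \emph{ideal} means a two-sided ideal $\Js$ of $\BH$ other than $\{0\}$ and $\BH$. It is \emph{normed} if it carries a complete norm with $\|K\|\leqslant\|K\|_\Js$ and $\|XKY\|_\Js\leqslant\|X\|\|K\|_\Js\|Y\|$.

Fang, Jiang, Ma, Shen, Shi and Wang \cite[Problem A]{FJMSSW} study the closure of the set of irreducible operators in the trace-class norm. Here we solve the complementary problem, which concerns the interior of that set, for all ideals at once.

\begin{problemB}
For which ideals $\Js$ does every $T\in\BH$ have a reducible perturbation $T+K$ with $K\in\Js$ and $\|K\|$ arbitrarily small? If $\Js$ is normed, can $\|K\|_\Js$ be made arbitrarily small?
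\end{problemB}

\subsection{Density problem of reducible operators}

Halmos \cite{Hal68} showed that the irreducible operators form a norm-dense $G_\delta$ set. They remain dense in the Schatten $p$-norm for $p>1$ \cite[Lemma 4.33]{Her}. In \cite{FJMSSW}, the case $p=1$ is settled for several classes of operators and is reduced to generators of type $\mathrm{II}_1$ factors. That question is not treated here.

The eighth of Halmos' ten problems \cite{Hal70} asks whether the reducible operators are norm dense as well. Voiculescu \cite{V76} deduced that they are from his noncommutative Weyl--von Neumann theorem. Write $S\sim_a T$ if $S$ is a norm limit of operators unitarily equivalent to $T$. He proved that every $T$ satisfies $T\sim_a T\oplus R$ for some $R$, and that $S\sim_a T$ implies unitary equivalence modulo $\KH$.

Obstructions to reducible approximation are known for matrices \cite{HS} and in type $\mathrm{II}_1$ factors without property $\Gamma$ \cite{SS}. A positive result for a class of operators in the hyperfinite factor appears in \cite{FJMS}.

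\subsection{Normed ideal perturbations and the Macaev ideal}

For one self-adjoint operator, the Weyl--von Neumann theorem holds modulo every normed ideal except the trace class \cite{Kur}. For the trace class, the Kato--Rosenblum theorem \cite{Kato,Ros} gives an obstruction.

For general operators, the relevant ideal is the \emph{Macaev ideal}
\[
 \Cs_\omega=\Big\{K:\ \|K\|_\omega:=\sum_{n\geqslant1}\frac{\mu_n(K)}{n}<\infty\Big\},
\]
where $\mu_1(K)\geqslant\mu_2(K)\geqslant\cdots$ are the singular values. It is a normed ideal containing $\Cs_p$ for all $p<\infty$. Voiculescu \cite{V79} extended his theorem to a normed ideal under the assumption that quasicentral approximate units exist for its norm. He later showed that such units always exist for normed ideals larger than $\Cs_\omega$, and that for $\Cs_\omega$ itself they do not exist for two isometries with orthogonal ranges; see \cite{V90} and the survey \cite{V18}.

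The absence of these units blocks the known proof, but it does not decide Problem B: an operator without them may well be reducible. For $\Cs_2$, special tuples that resist reduction come from irreducible representations of Kazhdan groups, through the Delorme--Guichardet theorem \cite{BHV}. That argument uses the Hilbert space structure of $\Cs_2$. We show that the obstruction extends to the whole Macaev ideal and is present for a typical operator.

\subsection{Main theorem and an outline of the proof}

\begin{theorem}[\textbf{Main Theorem}]\label{main}
\leavevmode
\begin{enumerate}
\item[$(1)$] Let $(\alpha_n)$ be a nonincreasing sequence of positive numbers with $\alpha_n\to0$ and $\sum_n\alpha_n/n=\infty$. For every $T\in\BH$ there is $K$ with $\mu_n(K)\leqslant\alpha_n$ for all $n$ such that $T+K$ has a reducing subspace of infinite dimension and codimension. If $S\sim_aT$, there is a unitary $U$ with $\mu_n(U^*SU-T)\leqslant\alpha_n$ for all $n$.

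\item[$(2)$] There is a norm-dense $G_\delta$ set $\Gs\subseteq\BH$ such that every $T\in\Gs$ has the following properties.
\begin{enumerate}
\item[$(a)$] There is $\varepsilon>0$ such that $T+K$ is irreducible whenever $K\in\Cs_\omega$ and $\|K\|<\varepsilon$.
\item[$(b)$] For every $K\in\Cs_\omega$, the operator $T+K$ is the direct sum of an irreducible operator and an operator on a finite-dimensional space, possibly $\{0\}$.
\item[$(c)$] If $T_1\sim_aT\sim_aT_2$ and $U^*T_1U-T_2\in\Cs_\omega$ for some unitary $U$, then $T_1$ and $T_2$ are unitarily equivalent.
\end{enumerate}
\end{enumerate}
\end{theorem}

Part $(2)$ is the principal result. Statements $(a)$ and $(b)$ strengthen Halmos' genericity theorem, and $(c)$ is a theorem of Kato--Rosenblum type in which the whole operator is preserved. Part $(1)$ refines Voiculescu's normed ideal theorem to individual singular values, and its proof follows his method and Arveson's \cite{V79,V90,Arv}.

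Together the two parts give the exact rate in the noncommutative Weyl--von Neumann theorem. For instance, the rate $1/\log(n+1)$ can always be achieved, while the rate $1/\log^{1+\delta}(n+1)$ fails generically for every $\delta>0$. They also answer Problem B.

\begin{corollary}\label{cor}
For an ideal $\Js$, the following are equivalent:
\begin{enumerate}
\item[$(1)$] $\Js\not\subseteq\Cs_\omega$;
\item[$(2)$] every $T\in\BH$ is a norm limit of reducible operators in $T+\Js$;
\item[$(3)$] the operators $T$ with this property form a nonmeager set;
\item[$(4)$] whenever $S\sim_aT$, there is a unitary $U$ with $U^*SU-T\in\Js$.
\end{enumerate}
If $\Js$ is normed, they are also equivalent to:
\begin{enumerate}
\item[$(5)$] the reducible operators are $\|\cdot\|_\Js$-dense in $\BH$.
\end{enumerate}
\end{corollary}

The method has a second application. Brown, Douglas and Fillmore \cite{BDF} asked whether the Calkin algebra $\BH/\KH$ has outer automorphisms. The answer is independent of ZFC: it is yes under the continuum hypothesis (Phillips and Weaver \cite{PW}) and no under the open coloring axiom (Farah \cite{Far}). For small ideals this independence disappears. Since $\KH/\Js$ is the largest proper ideal of $\BH/\Js$, every $*$-isomorphism between two such quotients induces an automorphism of the Calkin algebra.

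\begin{theorem}\label{aut}
Let $\Is$ and $\Js$ be ideals.
\begin{enumerate}
\item[$(1)$] If $\Js\subseteq\Cs_\omega$, every $*$-isomorphism $\theta\colon\BH/\Is\to\BH/\Js$ induces an inner automorphism of the Calkin algebra.
\item[$(2)$] If $\theta$ is as in $(1)$ and $\Js=\Cs_p$ with $1\leqslant p<\infty$, then $\Is=\Cs_p$ and $\theta$ is itself inner.
\item[$(3)$] Assume the continuum hypothesis. If $\Js$ is normed and $\Js\not\subseteq\Cs_\omega$, then some $*$-automorphism of $\BH/\Js$ induces an outer automorphism of the Calkin algebra.
\end{enumerate}
\end{theorem}

Part $(2)$ of the Main Theorem is proved in three steps.

\textbf{Step 1.} Given isometries $S_1,S_2$ with orthogonal ranges, put
\begin{equation}\label{psi}
 \Psi(X)=\tfrac12(S_1^*XS_1+S_2^*XS_2),\qquad \lambda(X)=S_1XS_1^*+S_2XS_2^*.
\end{equation}
If $X$ commutes with $S_1,S_2$ modulo $\Cs_\omega$, then $\Psi^n(X)$ converges to a compact perturbation $X_\infty$ of $X$. Moreover, $\|\Psi^n(K)\|=O(\|K\|_\omega/n)$.

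\textbf{Step 2.} On a dense open set of operators $T$, such isometries can be obtained from $T$ and $T^*$ by holomorphic functional calculus, in a way that ignores one corner of $T$.

\textbf{Step 3.} We have $[\Psi^n(X),T]=\Psi^n([X,\lambda^n(T)])$. Hence $X_\infty$ commutes with $T$ if, along a subsequence, $\lambda^n(T)$ is close to a polynomial in $T,T^*$ with commutator bound $o(n)$. Storing $\lambda^n(T)$ in the ignored corner shows that this condition is generic.

Section 2 contains the estimates on singular values. Section 3 carries out Steps 2 and 3. The Main Theorem is proved in Section 4, and Theorem \ref{aut} in Section 5.

\section{Preliminaries}

\subsection{Classical tools}

The algebra $C^*(T)$ and all representations are unital. For an operator between Hilbert spaces, $\mu_n(K)$ is its distance from the operators of rank less than $n$. We use the following facts from \cite{GK}. First,
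\begin{equation}\label{fan}
\begin{gathered}
 \mu_{m+n-1}(K+L)\leqslant\mu_m(K)+\mu_n(L),\\
 \sum_{j=1}^N|\langle K\xi_j,\eta_j\rangle|\leqslant\sum_{j=1}^N\mu_j(K),
\end{gathered}
\end{equation}
where $(\xi_j)$ and $(\eta_j)$ are orthonormal families. Second, if $K,L$ are compact and $\mu_n(K)\leqslant\mu_n(L)$ for all $n$, then $K=XLY$ for some contractions $X,Y$. Third, every ideal is self-adjoint and lies between the finite-rank operators and $\KH$. We also use that the Calkin algebra has trivial center \cite{Cal}.

\begin{theorem}[Voiculescu \cite{V76}]\label{voi}
If $\rho$ is a representation of $C^*(T)$ on a separable Hilbert space that annihilates $C^*(T)\cap\KH$, then $T\sim_aT\oplus\rho(T)$.
\end{theorem}

Such a representation on an infinite-dimensional space always exists, and it may be replaced by any countable multiple.

\subsection{Commutators with prescribed singular values}

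Call a sequence $\alpha$ \emph{admissible} if it satisfies the hypotheses of Theorem \ref{main}(1). Write $K\prec\alpha$ if $\mu_n(K)\leqslant\alpha_n$ for all $n$. For $r\in\mathbb N$, put $\alpha^{(r)}_n=\alpha_{rn}/r$.

If $\alpha$ is admissible, grouping the terms of $\sum\alpha_n/n$ shows that $\alpha^{(r)}$ is admissible, and that $\sum_m\alpha_{b^m}=\infty$ for every integer $b\geqslant2$. By \eqref{fan},
\begin{equation}\label{sum}
 K_1,\dots,K_r\prec\alpha^{(r)}\quad\Longrightarrow\quad K_1+\dots+K_r\prec\alpha.
\end{equation}

\begin{lemma}\label{slow}
Let $\Fs$ be a finite set of operators, closed under adjoints, on a separable Hilbert space $\Ls$. Let $\Ls_0\ne\{0\}$ be a finite-dimensional subspace and $\alpha$ an admissible sequence. There are finite-dimensional subspaces $\Ls_0\subseteq\Ls_1\subseteq\cdots$ with dense union and $\Fs\Ls_m\subseteq\Ls_{m+1}$, and numbers $\gamma_m>0$ with $\sum\gamma_m=\infty$, such that the following holds.

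Let $Q_m$ project onto $\Ls_m\ominus\Ls_{m-1}$, where $\Ls_{-1}=\{0\}$. If $f(0),f(1),\dots$ lie in the unit ball of a Hilbert space and $\|f(m+1)-f(m)\|\leqslant\gamma_m$, then the operator $W_f\xi=\sum_mQ_m\xi\otimes f(m)$ satisfies
\[
 (Z\otimes I)W_f-W_fZ\prec\alpha\qquad(Z\in\Fs).
\]
\end{lemma}

\begin{proof}
Let $\Ls_{m+1}$ be spanned by $\Ls_m$, $\Fs\Ls_m$ and the next vector of a fixed dense sequence. Then $\dim\Ls_m<b^{m+1}$ for some integer $b\geqslant2$ and all $m$. Put $c=1+\max_{Z\in\Fs}\|Z\|$ and $\gamma_m=\alpha_{b^{m+2}}/(2c)$.

Since $\Fs$ is closed under adjoints, $Q_jZQ_m=0$ for $|j-m|>1$. Hence $D=(Z\otimes I)W_f-W_fZ$ is given by
\[
 D\xi=\sum_{\pm}\sum_m Q_{m\pm1}ZQ_m\xi\otimes\big(f(m)-f(m\pm1)\big),
\]
where the term with index $-1$ is omitted. For each sign the summands are orthogonal. Thus $\|D\|\leqslant2c\gamma_0$, and the restriction of $D$ to $\Ls_k^\perp$ has norm at most $2c\gamma_k$. The first bound gives $\mu_n(D)\leqslant\alpha_n$ for $n<b$. The second gives $\mu_n(D)\leqslant\alpha_{b^{k+2}}\leqslant\alpha_n$ for $b^{k+1}\leqslant n<b^{k+2}$.
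\end{proof}

Taking the scalars $f(m)=\max\{0,1-\gamma_0-\dots-\gamma_{m-1}\}$ gives the following form of Voiculescu's quasicentral units.

\begin{corollary}\label{qc}
Let $\Fs\subseteq\BH$ be finite, $\Ls_0\subseteq\Hs$ a finite-dimensional subspace, and $\alpha$ admissible. There is a finite-rank operator $A$ with $0\leqslant A\leqslant I$ that is the identity on $\Ls_0$ and satisfies $[A,Z]\prec\alpha$ for $Z\in\Fs$.
\end{corollary}

\subsection{Averaging over two isometries}

Estimate $(2)$ below is a form of the computation behind Voiculescu's obstruction to quasicentral units in \cite{V90}. Here the Hilbert space need not be separable.

\begin{lemma}\label{avg}
Let $S_1,S_2$ be isometries with orthogonal ranges, and define $\Psi,\lambda$ by \eqref{psi}.
\begin{enumerate}
\item[$(1)$] $[\Psi^n(X),Z]=\Psi^n([X,\lambda^n(Z)])$ for all $X$ and $Z$.
\item[$(2)$] If $K$ is compact, then $\|\Psi^n(K)\|\to0$. If $K\in\Cs_\omega$, then
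\[
 \sum_{n\geqslant0}\|\Psi^n(K)\|\leqslant2\|K\|_\omega,\qquad
 \|\Psi^n(K)\|\leqslant\frac{2\|K\|_\omega}{n+1}.
\]
\item[$(3)$] If $[X,S_1],[X,S_2]\in\Cs_\omega$, then $\Psi^n(X)$ converges in norm to an operator $X_\infty$. The difference $X-X_\infty$ is compact, and its norm is at most $\|[X,S_1]\|_\omega+\|[X,S_2]\|_\omega$.
\item[$(4)$] If $[X,S_1],[X,S_2]\in\Cs_p$ with $1\leqslant p<\infty$, then $X-X_\infty\in\Cs_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part $(1)$ follows from $\lambda(Z)S_i=S_iZ$ and $S_i^*\lambda(Z)=ZS_i^*$.

The $2^n$ words $S_w$ of length $n$ in $S_1,S_2$ are isometries with orthogonal ranges, and $\Psi^n(K)=2^{-n}\sum_wS_w^*KS_w$. By \eqref{fan},
\[
 \|\Psi^n(K)\|\leqslant a_n:=2^{-n}\sum_{j\leqslant2^n}\mu_j(K).
\]
The sequence $(a_n)$ is nonincreasing, and it tends to $0$ if $K$ is compact. Moreover,
\[
 \sum_{n\geqslant0}a_n=\sum_j\mu_j(K)\sum_{n:\,2^n\geqslant j}2^{-n}\leqslant2\|K\|_\omega.
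\]
This proves $(2)$.

For $(3)$, put $K=\Psi(X)-X=\frac12\sum_iS_i^*[X,S_i]$. Then $\Psi^n(X)=X+\sum_{k<n}\Psi^k(K)$, and $(2)$ applies.

For $L\in\Cs_p$, the pinching inequality gives $\sum_i\|S_i^*LS_i\|_p^p\leqslant\|L\|_p^p$. Hence $\|\Psi(L)\|_p\leqslant2^{-1/p}\|L\|_p$, and in case $(4)$ the same series converges in $\Cs_p$.
\end{proof}

\section{Perturbation of generic operators}

For a representation $\pi$ of $C^*(T)$ and an operator $X$ on its space, put
\[
 \Delta_\pi(X)=\|[X,\pi(T)]\|_\omega+\|[X,\pi(T)^*]\|_\omega\in[0,\infty].
\]
In this section we show that, for generic $T$, every $X$ with $\Delta_\pi(X)<\infty$ is a compact perturbation of an element of the commutant.

\subsection{Storing an operator in a small perturbation}

Given projections $E_1,\dots,E_5$ with sum $I$, write $B^\circ=B-\sum_jE_jBE_j$ for the off-diagonal part of $B$. The next lemma combines Theorem \ref{voi} with a matrix device familiar from single generation problems \cite{OZ}. Polynomials are noncommutative.

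\begin{lemma}\label{store}
Let $T\in\BH$ and $\varepsilon>0$. There are a self-adjoint operator $A$ with finite spectrum, isometries $V_1,\dots,V_5$, and self-adjoint operators $B_Y$ indexed by the contractions $Y\in\BH$, such that:
\begin{enumerate}
\item[$(1)$] the projections $E_j=V_jV_j^*$ are spectral projections of $A$ with sum $I$;
\item[$(2)$] $T_Y:=A+iB_Y$ satisfies $\|T_Y-T\|<\varepsilon$;
\item[$(3)$] each of $V_1,\dots,V_5,Y$ is given by a polynomial in $E_1,\dots,E_5,B_Y^\circ$ whose coefficients do not depend on $Y$.
\end{enumerate}
In particular, there is one $*$-polynomial $q$ with $q(T_Y)=Y$ for every contraction $Y$.
\end{lemma}

\begin{proof}
By Theorem \ref{voi}, $T$ is within $\varepsilon/3$ of an operator commuting with five projections $E_j$ of infinite rank and sum $I$. Approximate the real parts of the five blocks by self-adjoint operators with finite, pairwise disjoint spectra. This gives $A+iB$ within $2\varepsilon/3$ of $T$ such that each $E_j$ is a polynomial in $A$ and commutes with $B$. Let $V_j$ be an isometry with range $E_j\Hs$.

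Put $Z_{1k}=I$ for $2\leqslant k\leqslant5$, and
\[
 (Z_{23},Z_{24},Z_{25},Z_{34},Z_{35},Z_{45})=(V_1,V_2,V_3,V_4,V_5,Y).
\]
With $\delta=\varepsilon/100$, define
\[
 B_Y=B+\delta\sum_{j<k}\big(V_jZ_{jk}V_k^*+V_kZ_{jk}^*V_j^*\big).
\]
Then $(1)$ and $(2)$ hold, and $E_jB_Y^\circ E_k=\delta V_jZ_{jk}V_k^*$ for $j<k$.

The first row and its adjoint give all the matrix units $V_aV_b^*$. Multiplying by these gives $V_aZ_{jk}V_b^*$ for all $a,b$ and all $j<k$. In particular we obtain $V_aV_lV_l^*$, and summing over $l$ gives $V_a$. Finally, $Y=V_4^*(V_4YV_5^*)V_5$. None of these formulas depends on $Y$.
\end{proof}

\subsection{Isometries that ignore a corner}

A \emph{chart} $\cf$ consists of disjoint open sets $\Omega_1,\dots,\Omega_5\subseteq\mathbb R$ and two polynomials $p_1,p_2$ in six variables. Let $T=A+iB$, with $A,B$ self-adjoint and the spectrum of $A$ contained in $\bigcup_j\Omega_j$. Let $E_j$ be the spectral projection of $A$ for $\Omega_j$, and put
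\[
 X_i=E_i\,p_i(E_1,\dots,E_5,B^\circ)\qquad(i=1,2).
\]
Let $\Os_\cf$ be the set of such $T$ for which $X_1^*X_1$ and $X_2^*X_2$ are invertible. For $T\in\Os_\cf$, define
\[
 S_i(T)=X_i(X_i^*X_i)^{-1/2}\in C^*(T).
\]
This is an isometry with range in $E_i\Hs$, so the two ranges are orthogonal. We write $\lambda_T$ for the associated map in \eqref{psi}.

The projections $E_j$ are Riesz integrals. Hence $\Os_\cf$ is open, and $S_i(T)$ is norm continuous on it. The operator $T_0$ in Lemma \ref{store} belongs to some $\Os_\cf$, with $X_i=V_i$. Therefore $\bigcup_\cf\Os_\cf$ is dense in $\BH$.

For a $*$-polynomial $q=\sum_wc_ww$, written in terms of words $w$, put
\[
 \ell(q,r)=\sum_{|w|\geqslant1}|c_w|\,|w|\,r^{|w|-1}.
\]
If $\Delta_\pi(X)<\infty$, the Leibniz rule gives
\begin{equation}\label{leib}
 \|[X,\pi(q(T))]\|_\omega\leqslant\ell(q,\|T\|)\,\Delta_\pi(X).
\end{equation}

\begin{lemma}\label{smooth}
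For $T\in\Os_\cf$ there is $C>0$ such that
\[
 \|[X,\pi(S_i(T))]\|_\omega\leqslant C\Delta_\pi(X)\qquad(i=1,2)
\]
for every representation $\pi$ of $C^*(T)$ and every $X$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ consist of the elements of $C^*(T)$ that satisfy an estimate of this form. It is a unital algebra containing $T$. It is closed under adjoints because $\Delta_\pi(X^*)=\Delta_\pi(X)$.

Let $Z\in\mathcal D$ be self-adjoint and $g$ holomorphic near its spectrum. Integrating
\[
 [X,(z-\pi(Z))^{-1}]=(z-\pi(Z))^{-1}[X,\pi(Z)](z-\pi(Z))^{-1}
\]
against $g$ along a contour independent of $\pi$ shows that $g(Z)\in\mathcal D$. Thus $E_j$, $B^\circ$, $X_i$ and $S_i(T)$ all lie in $\mathcal D$.
\end{proof}

For $m\geqslant1$, let $\Us_{\cf,m}$ be the set of $T\in\Os_\cf$ for which there are an integer $n\geqslant m$ and a $*$-polynomial $q$ with
\begin{equation}\label{good}
 \|q(T)-\lambda_T^n(T)\|<\frac1m,\qquad \ell(q,\|T\|)<\frac nm.
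\end{equation}

\begin{lemma}\label{dense}
The set $\Us_{\cf,m}$ is open and dense in $\Os_\cf$.
\end{lemma}

\begin{proof}
For fixed $n$ and $q$, both conditions in \eqref{good} are open.

To prove density, fix $T=A+iB\in\Os_\cf$. Take $0<\varepsilon<1/(2m)$ smaller than the distance from the spectrum of $A|_{E_1\Hs}$ to $\mathbb R\setminus\Omega_1$. Write $S_1=S_1(T)$ and $r=\|T\|+1$. The space $E_1\Hs$ contains the range of $S_1$, so it is infinite dimensional. The operators
\[
 Y_n=r^{-1}S_1\lambda_T^n(T)S_1^*\qquad(n\geqslant1)
\]
are contractions supported on it.

Apply Lemma \ref{store} to the corner $E_1TE_1$, acting on $E_1\Hs$. Let $T^{[n]}$ be obtained from $T$ by replacing this corner with the operator that stores $Y_n$. Then $\|T^{[n]}-T\|<\varepsilon$. The real part of $T^{[n]}$ does not depend on $n$, and by the choice of $\varepsilon$ its spectral projection for $\Omega_j$ is still $E_j$. The off-diagonal part $B^\circ$ is also unchanged. Consequently,
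\[
 T^{[n]}\in\Os_\cf,\qquad S_i(T^{[n]})=S_i(T),\qquad\lambda_{T^{[n]}}=\lambda_T.
\]

Consider the $C^*$-subalgebra of $\ell^\infty(\mathbb N,\BH)$ generated by $(T^{[n]})_n$ and the identity. It contains the constant sequences $E_j$, $B^\circ$ and $S_1$. It therefore contains $(E_1T^{[n]}E_1)_n$, and by the last assertion of Lemma \ref{store} it contains $(Y_n)_n$. Hence it contains $(\lambda_T^n(T))_n=(rS_1^*Y_nS_1)_n$. So there is a single $*$-polynomial $q$ with
\[
 \sup_n\|q(T^{[n]})-\lambda_T^n(T)\|<\frac1{2m}.
\]
Since $\lambda_T$ is contractive, every $T^{[n]}$ satisfies the first condition in \eqref{good} with this $q$ and the exponent $n$. Thus $T^{[n]}\in\Us_{\cf,m}$ as soon as $n\geqslant m$ and $n>m\,\ell(q,r)$.
\end{proof}

\subsection{Commutants modulo the Macaev ideal}

\begin{theorem}\label{rigid}
There is a norm-dense $G_\delta$ set $\Gs\subseteq\BH$ such that every $T\in\Gs$ has the following properties.
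\begin{enumerate}
\item[$(1)$] $T$ is irreducible, and $C^*(T)$ contains two isometries with orthogonal ranges.
\item[$(2)$] There is a constant $C$ such that, for every representation $\pi$ of $C^*(T)$ and every $X$ with $\Delta_\pi(X)<\infty$, there is $X_\infty\in\pi(C^*(T))'$ with $X-X_\infty$ compact and $\|X-X_\infty\|\leqslant C\Delta_\pi(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a maximal family of disjoint nonempty open sets $\mathcal W_\iota$, each contained in some $\Os_{\cf(\iota)}$. Its union is dense. By Lemma \ref{dense}, each set
\[
 \Us_m=\bigcup_\iota\big(\mathcal W_\iota\cap\Us_{\cf(\iota),m}\big)
\]
is open and dense. Let $\Gs$ consist of the irreducible operators in $\bigcap_m\Us_m$. By the theorems of Baire and Halmos \cite{Hal68}, it is a dense $G_\delta$ set. Since the $\mathcal W_\iota$ are disjoint, each $T\in\Gs$ lies in $\bigcap_m\Us_{\cf,m}$ for a single chart $\cf$. In particular, $(1)$ holds.

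Let $\Delta_\pi(X)<\infty$, and form $\Psi$ from $\pi(S_1(T))$ and $\pi(S_2(T))$. By Lemmas \ref{smooth} and \ref{avg}(3), the limit $X_\infty=\lim_n\Psi^n(X)$ exists, and $X-X_\infty$ is compact and satisfies the required bound.

Given $m$, take $n\geqslant m$ and $q$ as in \eqref{good}. By Lemma \ref{avg}(1), (2) and \eqref{leib},
\begin{align*}
 \|[\Psi^n(X),\pi(T)]\|
 &=\big\|\Psi^n\big([X,\pi(\lambda_T^n(T))]\big)\big\|\\
 &\leqslant\frac{2\|X\|}{m}+\frac{2}{n+1}\,\ell(q,\|T\|)\Delta_\pi(X)\\
 &\leqslant\frac{2\|X\|+2\Delta_\pi(X)}{m}.
\end{align*}
Letting $m\to\infty$ shows that $X_\infty$ commutes with $\pi(T)$. The same argument applies to $X^*$, and $(X^*)_\infty=(X_\infty)^*$. Hence $X_\infty$ also commutes with $\pi(T)^*$.
\end{proof}

\begin{corollary}\label{inter}
Let $T\in\Gs$, and let $\pi_1,\pi_2$ be representations of $C^*(T)$. If $\pi_1(Z)Y-Y\pi_2(Z)\in\Cs_\omega$ for $Z=T$ and $Z=T^*$, then $Y$ differs by a compact operator from an intertwiner of $\pi_2$ with $\pi_1$.
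\end{corollary}

\begin{proof}
Apply Theorem \ref{rigid} to $\pi_1\oplus\pi_2$ and $X=\left(\begin{smallmatrix}0&Y\\0&0\end{smallmatrix}\right)$, and take the upper right corner of $X_\infty$.
\end{proof}

\section{Proof of the Main Theorem}

Write $S\simeq T$ if for every admissible $\alpha$ there is a unitary $U$ with $U^*SU-T\prec\alpha$. By \eqref{sum}, this is an equivalence relation. We first sharpen Theorem \ref{voi}.

\begin{proposition}\label{absorb}
If $T$ and $\rho$ are as in Theorem \ref{voi}, then $T\simeq T\oplus\rho(T)$.
\end{proposition}

\begin{proof}
We may assume that $\rho$ acts on a nonzero space. Let $R$, acting on $\Ls$, be the direct sum of countably infinitely many copies of $\rho(T)$. We claim that for every admissible $\alpha$ there is an isometry $V\colon\Ls\to\Hs$ with
\begin{equation}\label{claim}
 TV-VR\prec\alpha,\qquad T^*V-VR^*\prec\alpha.
\end{equation}

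Apply Lemma \ref{slow} to $\{R,R^*\}$ and $\beta=\alpha^{(2)}$. Let $g$ be the unit-speed path in $\ell^2$ that follows the quarter circles from $e_1$ to $e_2$, from $e_2$ to $e_3$, and so on. Put $f(m)=g(\gamma_0+\dots+\gamma_{m-1})$. Then $W=W_f$ is an isometry.

Since $\sum\gamma_m=\infty$, the $k$th coordinate of $f(m)$ vanishes for all $m$ greater than some $m_k$. Put $\Ms_k=\Ls_{m_k}$ and $\Ms_k'=\Ls_{m_k+1}$. Then $W$ has range in $\bigoplus_k\Ms_k\otimes e_k$, and both $R$ and $R^*$ map $\Ms_k$ into $\Ms_k'$. Put $N_k=\sum_{j\leqslant k}\dim\Ms_j$ and $\delta_k=2^{-k}\beta_{N_k}$.

We choose isometries $V_k\colon\Ls\to\Hs$ such that the spaces $V_k\Ms'_k$ are mutually orthogonal and
\[
 \|TV_k-V_kR\|<\delta_k,\qquad\|T^*V_k-V_kR^*\|<\delta_k.
\]
At step $k$, Theorem \ref{voi} supplies infinitely many isometries $Y_j$ with orthogonal ranges that satisfy these bounds with $\delta_k/2$. Let $Q$ project onto the finite-dimensional space $\sum_{i<k}V_i\Ms_i'$. Then $\|QY_j\|\to0$, and we take $V_k$ to be the polar part of $(I-Q)Y_j$ for large $j$.

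Define an isometry $G\colon\bigoplus_k\Ms'_k\otimes e_k\to\Hs$ by $G(\xi\otimes e_k)=V_k\xi$, and put $V=GW$. Then
\[
 TV-VR=DW+G\big((R\otimes I)W-WR\big),
\]
where $D=TG-G(R\otimes I)$ on $\bigoplus_k\Ms_k\otimes e_k$. The second term is $\prec\beta$. If $N_l<n\leqslant N_{l+1}$, with $N_0=0$, then
\[
 \mu_n(D)\leqslant\sum_{k>l}\delta_k\leqslant\beta_{N_{l+1}}\leqslant\beta_n.
\]
So $TV-VR\prec\alpha$ by \eqref{sum}. The adjoints are treated in the same way, and \eqref{claim} follows.

Now use \eqref{claim} with $\alpha^{(4)}$. Put $P=VV^*$, and let $T'$ be the compression of $T$ to $(I-P)\Hs$. Then
\[
 T-(T'\oplus VRV^*)=(TV-VR)V^*+V(T^*V-VR^*)^*(I-P).
\]
Since $R\oplus\rho(T)$ is unitarily equivalent to $R$, each of $T$ and $T\oplus\rho(T)$ differs from a unitary copy of $T'\oplus R$ by two terms that are $\prec\alpha^{(4)}$. Another use of \eqref{sum} finishes the proof.
\end{proof}

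\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
\textbf{Part (1).} The first assertion is Proposition \ref{absorb}, with $\rho$ acting on an infinite-dimensional space.

Let $S=\lim_kU_k^*TU_k$. Then $\pi(Z)=\lim_kU_k^*ZU_k$ defines an isomorphism of $C^*(T)$ onto $C^*(S)$ that preserves singular values. It maps $\mathcal E=C^*(T)\cap\KH$ onto $C^*(S)\cap\KH$.

A nondegenerate representation of a $C^*$-algebra of compact operators is determined by the ranks of the images of its minimal projections. So the representations of $\mathcal E$ on $\overline{\mathcal E\Hs}$ and on $\overline{\pi(\mathcal E)\Hs}$ are unitarily equivalent. As $\mathcal E$ is an ideal of $C^*(T)$, the same unitary intertwines the actions of $C^*(T)$. Thus $T=T_c\oplus T_e$ and $S\cong T_c\oplus S_e$, where $T_e$ and $S_e$ come from representations that annihilate $\mathcal E$. Proposition \ref{absorb}, applied to $T$ and to $S$, gives
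\[
 T\simeq T\oplus S_e\cong S\oplus T_e\simeq S.
\]

\textbf{Part (2)(b).} Let $\Gs$ be the set in Theorem \ref{rigid}. Take $T\in\Gs$ and $K\in\Cs_\omega$. If a projection $P$ commutes with $T+K$, then $[P,T]$ and $[P,T^*]$ lie in $\Cs_\omega$. Since $T$ is irreducible, Theorem \ref{rigid} shows that $P$ is a scalar plus a compact operator. So $P$ has finite rank or finite corank.

It follows that the von Neumann algebra $C^*(T+K)'$ has no infinite family of orthogonal nonzero projections, and is therefore finite dimensional. Write $I$ as a finite sum of its minimal projections. Exactly one has infinite rank, and $T+K$ is irreducible on its range.

\textbf{Part (2)(a).} Approximate the two isometries in $C^*(T)$ by $*$-polynomials $q_1(T)$ and $q_2(T)$. For a sufficiently good approximation, there is $\varepsilon>0$ such that the row
\[
 \big(q_1(T+K)\ \ q_2(T+K)\big)\colon\Hs\oplus\Hs\to\Hs
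\]
is injective whenever $\|K\|<\varepsilon$. If $\Ls$ reduces $T+K$, this row maps $\Ls\oplus\Ls$ into $\Ls$. Hence $\Ls$ is zero or infinite dimensional, and $(a)$ follows from $(b)$.

\textbf{Part (2)(c).} As in Part (1), $T_i=\pi_i(T)$ for representations $\pi_1,\pi_2$ of $C^*(T)$. By Corollary \ref{inter}, there is an intertwiner $W$ with $W-U$ compact. Then $W$ is Fredholm, so $\ker W$ and $\ker W^*$ carry finite-dimensional representations of $C^*(T)$. Both are zero, because $C^*(T)$ contains two isometries with orthogonal ranges. Thus $W$ is invertible, and its polar part is a unitary intertwiner.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Suppose that $L\in\Js\setminus\Cs_\omega$. For $t>0$, the sequence $\alpha_n=t\mu_n(L)$ is admissible. If $K\prec\alpha$, then $K=tXLY$ with contractions $X,Y$. So Theorem \ref{main}(1) gives $(2)$, $(4)$ and $(5)$, and $(2)$ implies $(3)$.

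Suppose that $\Js\subseteq\Cs_\omega$. Theorem \ref{main}(2)(a) contradicts $(2)$, $(3)$ and $(5)$. For $T\in\Gs$, the reducible operator $T\oplus\rho(T)$ is approximately equivalent but not unitarily equivalent to $T$. Hence $(4)$ fails by Theorem \ref{main}(2)(c).
\end{proof}

\section{Automorphisms of quotients of $\BH$}

\subsection{Ideals contained in the Macaev ideal}

Let $\Js\subseteq\Cs_\omega$, and let $\theta\colon\BH/\Is\to\BH/\Js$ be a $*$-isomorphism. We abbreviate $\theta(Z+\Is)$ to $\theta(Z)$. Averaging produces a completely positive lifting of $\theta$. The use of one subalgebra to control another that commutes with it is in the spirit of Popa's spectral gap arguments \cite{Popa}.

\begin{lemma}\label{lift}
There is a completely positive map $\Theta\colon\BH\to\BH$ such that $\Theta(Z)$ agrees with $\theta(Z)$ modulo $\KH$ for every $Z$. If $\Js=\Cs_p$ with $1\leqslant p<\infty$, then $\Theta(Z)+\Cs_p=\theta(Z)$.
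\end{lemma}

\begin{proof}
Identify $\Hs$ with $\Hs\otimes\Hs$. We obtain a unital $*$-homomorphism $\kappa(Z)=I\otimes Z$ of $\BH$ into itself, and an isometry $R$ with $R^*\kappa(Z)R=Z$. On the first tensor factor, choose isometries $S_1,S_2$ with orthogonal ranges such that $I-S_1S_1^*-S_2S_2^*$ has infinite rank. They commute with the range of $\kappa$.

We first lift $\theta(S_1),\theta(S_2)$ to isometries with orthogonal ranges. Let $Y\colon\Hs\oplus\Hs\to\Hs$ be a row of arbitrary lifts, with polar decomposition $Y=U|Y|$. The entries of $|Y|-I=(Y^*Y-I)(|Y|+I)^{-1}$ lie in $\Js$. So $U$ is also a row of lifts, and it has finite-dimensional kernel. The projection $I-UU^*$ is not compact. Adding a finite-rank partial isometry to $U$ therefore gives an isometric row of lifts $(S_1'\ S_2')$. Form $\Psi$ from $S_1',S_2'$.

For $Z\in\BH$, any lift $X$ of $\theta(\kappa(Z))$ commutes with $S_1',S_2'$ modulo $\Js$. Put $\Lambda(Z)=\lim_n\Psi^n(X)$. By Lemma \ref{avg}, the limit exists and does not depend on the lift. Moreover, $\Lambda(Z)-X$ is compact, and it lies in $\Cs_p$ when $\Js=\Cs_p$.

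The map $\Lambda$ is linear. If $G$ is a square matrix over $\BH$ and $\widetilde G$ lifts $\theta(\kappa(G))$ entrywise, then $\widetilde G^*\widetilde G$ is a positive lift of $\theta(\kappa(G^*G))$. Since $\Psi$ is completely positive, so is $\Lambda$. Finally, let $R'$ lift $\theta(R)$ and put $\Theta(Z)=R'^*\Lambda(Z)R'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{aut}(1) and (2)}]
In Steps 1--3, the symbol $\equiv$ denotes equality modulo compact operators. Note that $\Theta(\BH)+\KH=\BH$, and that $\Theta(Z)$ is compact only when $Z$ is.

\textbf{Step 1.} By Stinespring's theorem, $\Theta(Z)=W^*\sigma(Z)W$, where $\sigma$ is a representation of $\BH$ on a Hilbert space $\Ls$ and $W\colon\Hs\to\Ls$ is bounded. Put $D(Z)=\sigma(Z)W-W\Theta(Z)$. Then
\[
 D(Z)^*D(Z)=\Theta(Z^*Z)-2\Theta(Z)^*\Theta(Z)+\Theta(Z)^*\Theta(I)\Theta(Z).
\]
Hence $D(Z)$ is compact, and $D(Z)\in\Cs_{2p}$ when $\Js=\Cs_p$.

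It follows that, for a projection $P\in\sigma(\BH)'$, the operator $W^*PW$ commutes with every $\Theta(Z)$ modulo $\KH$. So $W^*PW\equiv c(P)I$ for a scalar $c(P)\geqslant0$.

\textbf{Step 2.} Let $P_0$ project onto the orthogonal complement of $\sigma(\KH)\Ls$. On $(I-P_0)\Ls$, the representation $\sigma$ is a multiple of the identity representation. Thus $I=P_0+\sum_iG_iG_i^*$, where the $G_i\colon\Hs\to\Ls$ are isometries with $\sigma(Z)G_i=G_iZ$.

We show that $P_0W$ is compact. An uncountable almost disjoint family of infinite subsets of $\mathbb N$ gives projections $E_a\in\BH$ of infinite rank whose pairwise products have finite rank. The projections $\sigma(E_a)P_0$ are mutually orthogonal. Since $W$ has separable range, $\sigma(E_a)P_0W=0$ for some $a$. Then $c(P_0)\Theta(E_a)\equiv W^*P_0\sigma(E_a)W=0$, and so $c(P_0)=0$.

\textbf{Step 3.} We claim that some $G_i^*W$ is not compact. Suppose otherwise. Then $QW$ is compact whenever $Q$ is the sum of $P_0$ and finitely many $G_iG_i^*$. These projections commute with $\sigma$ and increase to $I$. We can therefore choose, inductively, an orthonormal sequence $(\xi_j)$ and projections $Q_j$ of this form with
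\[
 \|(I-Q_j)W\xi_j\|<1/j,\qquad\|Q_jW\xi_{j+1}\|<1/j.
\]
Then $\langle\Theta(Z)\xi_j,\xi_{j+1}\rangle\to0$ for every $Z$. The same follows for every operator in $\Theta(\BH)+\KH=\BH$. This is false for an operator that shifts $\xi_j$ to $\xi_{j+1}$, which proves the claim.

Fix a noncompact $F=G_i^*W$. By Step 1, $F^*F\equiv cI$ with $c>0$, and
\begin{equation}\label{F}
 ZF-F\Theta(Z)=G_i^*D(Z).
\end{equation}
By \eqref{F} and its adjoint, $FF^*$ is central modulo $\KH$. Hence $c^{-1/2}F$ is unitary modulo $\KH$, and $\Theta(Z)\equiv c^{-1}F^*ZF$. This proves $(1)$.

\textbf{Step 4.} Let $\Js=\Cs_p$. Take an inverse $F'$ of the Fredholm operator $F$ modulo finite-rank operators, and put $Y=WF'$. By Step 1 and \eqref{F},
\begin{equation}\label{Y}
 \sigma(Z)Y-YZ\in\Cs_{2p}\qquad(Z\in\BH).
\end{equation}

Choose $T\in\Gs$ within $1/4$ of a rank-one projection. Then $C^*(T)$ contains a rank-one spectral projection of $\operatorname{Re}T$. Being irreducible, it contains $\KH$. By Corollary \ref{inter}, $Y=Y_0+Y_1$, where $Y_1$ is compact and $\sigma(K)Y_0=Y_0K$ for all $K\in\KH$. For $Z\in\BH$ we get $\sigma(Z)Y_0K=\sigma(ZK)Y_0=Y_0ZK$. Hence $\sigma(Z)Y_0=Y_0Z$.

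Thus $Y_1$ also satisfies \eqref{Y}. Take any isometries $S_1,S_2$ on $\Hs$ with orthogonal ranges, and apply Lemma \ref{avg} to $\sigma(S_i)\oplus S_i$ and $X=\left(\begin{smallmatrix}0&Y_1\\0&0\end{smallmatrix}\right)$. Since $X$ is compact, $X_\infty=0$, and so $Y_1\in\Cs_{2p}$.

The operator $Y_0^*Y_0$ is scalar, and $Y_0\ne0$ because $Y$ is not compact. So $V=Y_0/\|Y_0\|$ is an isometry with $\sigma(Z)V=VZ$. Put $U=V^*W$ and $W'=(I-VV^*)W$. Since $W-YF$ has finite rank, $W'\in\Cs_{2p}$ and $U-\|Y_0\|F$ is compact. Therefore
\[
 \Theta(Z)-U^*ZU=W'^*\sigma(Z)W'\in\Cs_p.
\]
The operator $U$ is Fredholm and $U^*U-I\in\Cs_p$, so $U$ is unitary modulo $\Cs_p$. We have shown that $\theta(Z+\Is)=U^*ZU+\Cs_p$. Comparing kernels gives $\Is=\Cs_p$, and $\theta$ is inner.
\end{proof}

\subsection{Normed ideals not contained in the Macaev ideal}

Let $\Js\not\subseteq\Cs_\omega$ be normed, and let $\equiv$ now denote equality modulo $\Js$. As in \cite{PW,Far}, we assemble an automorphism from a transfinite sequence of inner ones.

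For a countable set $\Ss\subseteq\BH$, let $N(\Ss)$ consist of the unitaries $W$ for which there are unitaries $W_k\equiv W$ with
\[
 W_k\to I\ \text{strongly},\qquad\|[W_k,Z]\|_\Js\to0\quad(Z\in\Ss).
\]
This is a group. Its elements commute with $\Ss$ modulo $\Js$, and it shrinks as $\Ss$ grows. Fix an orthonormal basis $(e_n)$ of $\Hs$.

\begin{lemma}\label{succ}
The group $N(\Ss)$ contains a unitary that is not scalar modulo $\KH$.
\end{lemma}

\begin{proof}
Apply Corollary \ref{qc} with small multiples of the singular value sequence of an operator in $\Js\setminus\Cs_\omega$. We obtain finite-rank operators $0\leqslant A_n\leqslant I$ with $\sum_n\|[A_n,Z]\|_\Js<\infty$ for each $Z\in\Ss$. We may require that $A_{n+1}$ be the identity on the range of $A_n$, on $e_n$, and on a unit vector $\xi_n$ orthogonal to the range of $A_n$. Then the $A_n$ commute and increase to $I$.

Put $H_k=\sum_{n\geqslant k}(A_{2n}-A_{2n-1})$ and $W_k=\exp(iH_k)$. The $H_k$ are commuting positive contractions that tend strongly to $0$, and $H_1-H_k$ has finite rank. Hence $W_k\equiv W_1$. By the exponential series, $\|[W_k,Z]\|_\Js\leqslant e\|[H_k,Z]\|_\Js\to0$ for $Z\in\Ss$. So $W_1\in N(\Ss)$.

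The vectors $\xi_n$ are orthonormal, with $W_1\xi_{2n-1}=e^{i}\xi_{2n-1}$ and $W_1\xi_{2n}=\xi_{2n}$. Thus $W_1$ is not scalar modulo $\KH$.
\end{proof}

\begin{lemma}\label{limit}
Let $\Ss_1\subseteq\Ss_2\subseteq\cdots$ be countable sets, and let $U_n$ be unitaries with $U_n^*U_{n+1}\in N(\Ss_n)$. There is a unitary $U$ with $U_n^*U\in N(\Ss_n)$ for all $n$.
\end{lemma}

\begin{proof}
Take increasing finite sets $\Fs_n\subseteq\Ss_n$ with union $\bigcup_n\Ss_n$. Put $P_1=U_1$. Given $P_n$, choose a unitary $W_n\equiv U_n^*U_{n+1}$ with $\|[W_n,Z]\|_\Js<2^{-n}$ for $Z\in\Fs_n$. Take it so close to $I$ in the strong topology that $P_{n+1}=P_nW_n$ satisfies
\[
 \|(P_{n+1}-P_n)e_j\|+\|(P_{n+1}-P_n)^*e_j\|<2^{-n}\qquad(j\leqslant n).
\]
Then $P_n\equiv U_n$, and $P_n$ converges $*$-strongly to a unitary $U$.

The unitaries $R_n=P_n^*U$ tend strongly to $I$ and satisfy $R_n=W_nR_{n+1}$. For $Z\in\Fs_k$, it follows that
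\[
 [R_k,Z]=\sum_{n\geqslant k}W_k\cdots W_{n-1}[W_n,Z]R_{n+1},
\]
and so $\|[R_k,Z]\|_\Js\leqslant2^{1-k}$.

Fix $n$. For $k>n$ we have $U_n^*U_k\in N(\Ss_n)$. Hence we can choose unitaries $G_k\equiv U_n^*U_k$ with $G_k\to I$ strongly and $\|[G_k,Z]\|_\Js\to0$ for $Z\in\Ss_n$. Since $G_kR_k\equiv U_n^*U$, the sequence $(G_kR_k)_k$ shows that $U_n^*U\in N(\Ss_n)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{aut}(3)}]
Enumerate $\BH$ as $\{Z_\gamma:\gamma<\omega_1\}$. We construct unitaries $U_\gamma$ and increasing countable sets $\Ss_\gamma$ such that:
\begin{enumerate}
\item[(i)] $U_\beta^*U_\gamma\in N(\Ss_\beta)$ for $\beta<\gamma$;
\item[(ii)] $Z_\gamma$ and $U_\gamma^*Z_\gamma U_\gamma$ belong to $\Ss_\gamma$;
\item[(iii)] $U_\gamma YU_\gamma^*-Z_\gamma YZ_\gamma^*$ is not compact for some $Y\in\Ss_\gamma$.
\end{enumerate}

At stage $\gamma$, there is a unitary $U$ with $U_\beta^*U\in N(\Ss_\beta)$ for all $\beta<\gamma$. Take $I$ at the start and the preceding unitary at a successor. At a limit, apply Lemma \ref{limit} along a cofinal sequence.

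Let $W\in N(\bigcup_{\beta<\gamma}\Ss_\beta)$ be given by Lemma \ref{succ}. The unitaries $U$ and $UW$ induce different automorphisms of the Calkin algebra. So at least one of them, which we call $U_\gamma$, makes the difference in (iii) noncompact for some $Y$. Form $\Ss_\gamma$ by adjoining $Y$ and the two operators in (ii) to $\bigcup_{\beta<\gamma}\Ss_\beta$.

Define $\theta(Z+\Js)=U_\gamma ZU_\gamma^*+\Js$, where $\gamma$ is any index with $Z\in\Ss_\gamma$. By (i), the value does not depend on $\gamma$. On every finite set, $\theta$ agrees with an inner automorphism, so it is a well-defined injective $*$-homomorphism. It is surjective by (ii). By (iii), the automorphism that it induces on the Calkin algebra is outer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arv} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property $(T)$}, Cambridge University Press, 2008.

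\bibitem{BDF} L. G. Brown, R. G. Douglas and P. A. Fillmore, \emph{Extensions of $C^*$-algebras and $K$-homology}, Ann. of Math. \textbf{105} (1977), 265--324.

\bibitem{Cal} J. W. Calkin, \emph{Two-sided ideals and congruences in the ring of bounded operators in Hilbert space}, Ann. of Math. \textbf{42} (1941), 839--873.

\bibitem{FJMSSW} J. Fang, C. Jiang, M. Ma, J. Shen, R. Shi and T. Wang, \emph{Density of irreducible operators in the trace-class norm}, arXiv:2504.17190.

\bibitem{FJMS} J. Fang, C. Jiang, M. Ma and R. Shi, \emph{A formal representation of shift structures in the hyperfinite type $\mathrm{II}_1$ factor}, arXiv:2610.22028.

\bibitem{Far} I. Farah, \emph{All automorphisms of the Calkin algebra are inner}, Ann. of Math. \textbf{173} (2011), 619--661.

\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, American Mathematical Society, 1969.

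\bibitem{Hal68} P. R. Halmos, \emph{Irreducible operators}, Michigan Math. J. \textbf{15} (1968), 215--223.

\bibitem{Hal70} P. R. Halmos, \emph{Ten problems in Hilbert space}, Bull. Amer. Math. Soc. \textbf{76} (1970), 887--933.

\bibitem{Her} D. A. Herrero, \emph{Approximation of Hilbert space operators}, Vol. 1, 2nd ed., Longman, 1989.

\bibitem{HS} D. A. Herrero and S. J. Szarek, \emph{How well can an $n\times n$ matrix be approximated by reducible ones?}, Duke Math. J. \textbf{53} (1986), 233--248.

\bibitem{Kato} T. Kato, \emph{Perturbation of continuous spectra by trace class operators}, Proc. Japan Acad. \textbf{33} (1957), 260--264.

\bibitem{Kur} S. T. Kuroda, \emph{On a theorem of Weyl--von Neumann}, Proc. Japan Acad. \textbf{34} (1958), 11--15.

\bibitem{OZ} C. L. Olsen and W. R. Zame, \emph{Some $C^*$-algebras with a single generator}, Trans. Amer. Math. Soc. \textbf{215} (1976), 205--217.

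\bibitem{PW} N. C. Phillips and N. Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. \textbf{139} (2007), 185--202.

\bibitem{Popa} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008), 981--1000.

\bibitem{Ros} M. Rosenblum, \emph{Perturbation of the continuous spectrum and unitary equivalence}, Pacific J. Math. \textbf{7} (1957), 997--1010.

\bibitem{SS} J. Shen and R. Shi, \emph{Reducible operators in non-$\Gamma$ type $\mathrm{II}_1$ factors}, arXiv:1907.00573.

\bibitem{V76} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\bibitem{V79} D. Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory \textbf{2} (1979), 3--37.

\bibitem{V90} D. Voiculescu, \emph{On the existence of quasicentral approximate units relative to normed ideals. Part I}, J. Funct. Anal. \textbf{91} (1990), 1--36.

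\bibitem{V18} D. Voiculescu, \emph{Commutants mod normed ideals}, arXiv:1810.12497.

\end{thebibliography}

\end{document}
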